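\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Con}{\mathrm{Con}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\lio}{\mathrm{lim}^\omega}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\kk}{\mathbf k}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Asymptotic cones of $\SL_n(\Z)$ and nonstandard integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the asymptotic cones of $\SL_n(\Z)$, $n\ge 3$, up to homeomorphism. A complete invariant is the ring of nonstandard integers whose logarithms are at most linear in the scaling constants. We deduce in ZFC that $\SL_n(\Z)$ has continuum many pairwise non-homeomorphic asymptotic cones. The exact number is $2^{\aleph_0}$ if the Continuum Hypothesis holds and $2^{2^{\aleph_0}}$ otherwise. Thus the uniqueness of asymptotic cones, known for lattices of rank one and, under the Continuum Hypothesis, for uniform lattices in $\SL_n(\R)$, fails for the simplest non-uniform lattices of higher rank.
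\end{abstract}

\maketitle

\section{Introduction}

An asymptotic cone $\Con^\omega(G,d)$ of a finitely generated group $G$ involves two choices, a non-principal ultrafilter $\omega$ and a scaling sequence $d=(d_i)$. Gromov \cite{Gro} asked whether these choices can affect the topology of the cone. They can. Thomas and Velickovic \cite{TV} found a group with two non-homeomorphic cones, and Dru\c tu and Sapir \cite{DS} found one with continuum many. Finitely presented groups with two and with infinitely many cones appear in \cite{OlS} and \cite{OO}. All these groups were designed to look different at different scales.

For lattices in semisimple Lie groups the known results point the other way. The cones of a uniform lattice of rank one are all isometric to one $\R$-tree \cite{DP}. Osin and Sapir \cite{OS}, and independently Sisto \cite{Si}, proved that the cones of a relatively hyperbolic group are determined by those of its peripheral subgroups. Hence all cones of a non-uniform lattice of rank one are bi-Lipschitz equivalent. Kramer, Shelah, Tent and Thomas \cite{KSTT} proved that a uniform lattice in $\SL_n(\R)$, $n\ge 3$, has one cone up to homeomorphism if the Continuum Hypothesis (CH) holds, and $2^{2^{\aleph_0}}$ cones if it fails. In particular, ZFC cannot exhibit two different cones of such a lattice.

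This leaves the non-uniform lattices of higher rank, beginning with $\SL_3(\Z)$. Their cones were studied in \cite{Dr,DMS}, but to our knowledge Gromov's question has remained open for them, with or without CH. We answer it for $\SL_n(\Z)$ by classifying the cones.

\begin{defn}\label{ring}
Let $\ZZ(\omega,d)$ be the subring of the ultrapower $\prod^\omega\Z$ formed by the sequences $(x_i)$ such that, for some constant $C$, we have $|x_i|\le e^{Cd_i}$ $\omega$-almost surely.
\end{defn}

\begin{thm}\label{main1}
Let $n\ge 3$ and $\Gamma=\SL_n(\Z)$. For any non-principal ultrafilters $\omega,\omega'$ and scaling sequences $d,d'$, the following are equivalent.
\begin{enumerate}
\item $\Con^\omega(\Gamma,d)$ and $\Con^{\omega'}(\Gamma,d')$ are homeomorphic.
\item $\Con^\omega(\Gamma,d)$ and $\Con^{\omega'}(\Gamma,d')$ are bi-Lipschitz equivalent.
\item The rings $\ZZ(\omega,d)$ and $\ZZ(\omega',d')$ are isomorphic.
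\end{enumerate}
\end{thm}

The ring $\ZZ(\omega,d)$ remembers arithmetic properties of the scale. This gives the next result, whose first part needs no set-theoretic assumption.

\begin{thm}\label{main2}
Let $n\ge 3$ and $\Gamma=\SL_n(\Z)$.
\begin{enumerate}
\item The group $\Gamma$ has at least $2^{\aleph_0}$ pairwise non-homeomorphic asymptotic cones. They can be obtained by fixing any $\omega$ and varying $d$, or by fixing $d_i=i$ and varying $\omega$.
\item The number of asymptotic cones of $\Gamma$ up to homeomorphism is exactly $2^{\aleph_0}$ if CH holds, and $2^{2^{\aleph_0}}$ otherwise.
\end{enumerate}
\end{thm}

\begin{ex}
Let $d_i=2^{(2i)^2}$ and $d_i'=2^{(2i+1)^2}$. Whatever the ultrafilters are, $\Con^\omega(\SL_3(\Z),d)$ is not homeomorphic to $\Con^{\omega'}(\SL_3(\Z),d')$; see Lemma \ref{scale}.
\end{ex}

The universal tree-graded spaces of \cite{OS} carry the classification over to other groups.

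\begin{cor}\label{relhyp}
Let $n\ge3$, and let $G$ be a finitely generated group hyperbolic relative to a non-empty finite collection of proper subgroups isomorphic to $\SL_n(\Z)$. Then Theorems \ref{main1} and \ref{main2} hold with $G$ in place of $\Gamma$.
\end{cor}

Under CH the invariant becomes a first order one. For $N\in\N$, let $[0,N]$ denote the set $\{0,\dots,N\}$ with the ternary relations $x+y=z$ and $xy=z$.

\begin{thm}[Assuming CH]\label{main3}
The conditions of Theorem \ref{main1} hold if and only if there are positive integers $N_i,N_i'$ such that
$$
0<\lio\frac{\log N_i}{d_i}<\infty,\qquad 0<\mathrm{lim}^{\omega'}\frac{\log N'_i}{d'_i}<\infty,
$$
and the ultraproducts $\prod^\omega[0,N_i]$ and $\prod^{\omega'}[0,N_i']$ are elementarily equivalent.
\end{thm}

The proof has a partial parallel in \cite{OS}. There a cone is examined through its germs at a single point. Sequences of group elements of length $o(d_i)$ fix that point and turn one germ into many others, and the germs then govern the maps between cones. In a tree-graded cone, the germs of a given type form a set with no further structure. Only its cardinality matters, and uniqueness follows. We work with germs of Weyl sectors. To multiply them we use sequences of sublinear length in $\GL_n(\R)$. These do not preserve the cone of the lattice, but the generic ones keep any given flat part of it inside the cone. The germs now carry an incidence geometry, and the outcome is the opposite one: every homeomorphism comes from an isomorphism of fields. Theorem \ref{main3} uses the saturation argument of \cite{KSTT} and \cite[Section 7]{OS}.

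Several other ideas are borrowed. The recognition of sectors as minimal intersections of topological balls goes back to Kleiner and Leeb \cite{KL}; see also \cite{KSTT}. Flats that stay near a lattice orbit, and the extension of a partially defined boundary map, are central to the proofs of quasi-isometric rigidity by Eskin \cite{Esk} and Dru\c tu \cite{Dr}. Those proofs start from a quasi-isometry of the group, whereas we have only a homeomorphism between two cones. Our Corollary \ref{gen} is a version of Kleinbock's ``almost all versus no'' principle \cite{Kl}, and rests on the non-divergence theorem of Kleinbock and Margulis \cite{KM}. The integers are recovered from the rationals by J.~Robinson's definition \cite{Rob}. We do not treat other non-uniform lattices of higher rank.

Section 2 describes the cone of $\SL_n(\Z)$ as a subset of a building. Section 3 constructs apartments inside that subset, and Section 4 shows that homeomorphisms preserve them. In Section 5 we extend homeomorphisms to the building. Theorem \ref{main1} is proved in Section 6, and the remaining results in Section 7.

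\section{Preliminaries}

\noindent{\bf Notation.} We fix $n\ge 3$ and put $r=n-1$. A scaling sequence is a sequence of positive reals with $\lio d_i=\infty$. Objects attached to a second pair $(\omega',d')$ carry primes. A \emph{germ} at a point $y$ is a class of subsets that agree in a neighborhood of $y$.

\medskip

\noindent{\bf The valued field.} For $x=(x_i)\in\prod^\omega\R$ put
$$
\|x\|=\exp\Big(\lio\frac{\log|x_i|}{d_i}\Big)\in[0,\infty].
$$
The quotient $K=\{\|x\|<\infty\}/\{\|x\|=0\}$ is a field, and $\|\cdot\|$ is a non-archimedean absolute value on $K$ that takes all positive values. Let $\OO=\{\|x\|\le 1\}$ be the valuation ring and $\kk$ the residue field. The word \emph{unit} refers to $\OO^\times$. The field $\kk$ contains $\R$, so every element of $\OO$ is a sum of two units. Non-zero elements of $\ZZ=\ZZ(\omega,d)$ have norm at least $1$. Hence $\ZZ$ and its field of fractions $\QQ$ embed in $K$.

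The norm of a vector, a matrix or a polynomial over $K$ is the largest norm of a coefficient. If $P$ is a polynomial in $m$ variables, possibly vector-valued, then $\|P\|=\max_{s\in\OO^m}\|P(s)\|$, because $\kk$ is infinite.

\medskip

\noindent{\bf The building.} Let $X$ be the cone, with respect to $(\omega,d)$, of the symmetric space $\GL_n(\R)/\R^\times\mathrm O(n)$, with base point $o$. We recall its standard description; see \cite{KL,KT,Par}. The group $\GL_n(K)$ acts on $X$ by isometries, $\SL_n(K)$ is transitive, and the stabilizer of $o$ is $K^\times\GL_n(\OO)$. So the points of $X$ are the homothety classes of lattices $g\OO^n\subset K^n$.

A basis $e_1,\dots,e_n$ of $K^n$ defines an \emph{apartment} $A$. It consists of the classes of the lattices $\bigoplus a_j\OO e_j$, and the coordinates $\xi_j=\log\|a_j\|$ identify it with the Euclidean space $\R^n/\R(1,\dots,1)$. A proper non-zero subspace spanned by some of the $e_j$ is said to \emph{belong} to $A$. The basis is \emph{adapted} to a point $y$ if $y$ is the class of $\bigoplus\OO e_j$. \emph{Walls} are the hyperplanes $\xi_j-\xi_l=\mathrm{const}$. The walls through $y\in A$ cut $A$ into closed simplicial cones, the \emph{sectors} with tip $y$. Their faces of all dimensions are called \emph{faces}, and the one-dimensional ones are called \emph{edges}. The standard sector is $V=\{\xi_1\ge\dots\ge\xi_n\}$; it meets every orbit of $\GL_n(\OO)$ exactly once.

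A matrix $g$ with $\|\det g\|=1$ fixes $\xi\in A$ if and only if
\begin{equation}\label{fix}
\log\|g_{jl}\|\le \xi_j-\xi_l\quad\text{for all } j,l.
\end{equation}
The following familiar facts are consequences of this formula.
\begin{enumerate}
\item[(B$_1$)] Upper triangular matrices in $\GL_n(\OO)$ fix $V$ pointwise. Any given point is fixed by the group $1+tM_n(\OO)$ once $\|t\|$ is small.
\item[(B$_2$)] The edges with tip $y$ correspond bijectively to the proper non-zero subspaces $W\subset K^n$; we write them as $[y,W)$. Any two sectors have subsectors that lie in a common apartment.
\item[(B$_3$)] The germs at $y$ of the faces with tip $y$ are closed under intersection. Ordered by inclusion, they form the complex of flags in $\kk^n$. In a basis adapted to $y$, the germ of $[y,W)$ corresponds to the reduction of $W\cap\OO^n$.
\end{enumerate}

\begin{thm}[{\cite[Theorem 5.2.1, Proposition 4.6.1, Section 6.2]{KL}}]\label{KL}
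The space $X$ is a complete CAT(0) space with the following properties.
\begin{enumerate}
\item[(a)] Every subset isometric to $\R^r$ is an apartment.
\item[(b)] If $D\subset X$ is homeomorphic to a closed $r$-ball and $y\in D\setminus\partial D$, then the germ of $D$ at $y$ is a finite union of germs of sectors with tip $y$.
\end{enumerate}
\end{thm}

\medskip

\noindent{\bf The cone of $\SL_n(\Z)$.} By the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}, the orbit map from $\SL_n(\Z)$ to the symmetric space is a quasi-isometric embedding. Hence $\Con^\omega(\SL_n(\Z),d)$ is bi-Lipschitz equivalent to the subspace
$$
Y=\SL_n(\ZZ)\,o\subset X,
$$
and the distance from $\gamma_1o$ to $\gamma_2o$ is comparable to $\log\|\gamma_1^{-1}\gamma_2\|$.

For $w\in\bigwedge^lK^n$ and a point $p=ao$ with $\|\det a\|=1$, put $\|w\|_p=\|a^{-1}w\|$. This is a well-defined continuous function of $p$. An \emph{integral vector} is a non-zero element of $\bigwedge^l\ZZ^n$ for some $1\le l\le n$.

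\begin{lem}\label{Y}
If $p\in Y$, then $\|w\|_p\ge1$ for all integral vectors $w$. Conversely, if $\|w\|_p\ge 1$ for all non-zero $w\in\ZZ^n$, then $p\in Y$. In particular, $Y$ is closed.
\end{lem}

\begin{proof}
The first claim holds because $\SL_n(\ZZ)$ permutes the integral vectors. For the second, write $p=ao$ with $a=(a_i)$, $a_i\in\SL_n(\R)$. A shortest non-zero vector of $a_i^{-1}\Z^n$ has bounded length by Minkowski's theorem. So these vectors come from an element of $\ZZ^n$, and by assumption their lengths are $e^{o(d_i)}$. A unimodular lattice has a basis for which the product of the lengths is bounded in terms of $n$. Hence there are $\gamma_i\in\SL_n(\Z)$ with $|a_i^{-1}\gamma_i|=e^{o(d_i)}$. Then $\gamma=(\gamma_i)\in\SL_n(\ZZ)$ and $p=\gamma o$.
\end{proof}

\medskip

\noindent{\bf Non-divergence.} The next statement is \cite[Theorem 5.2]{KM} for polynomial maps. The hypothesis of that theorem that the relevant functions are $(C,\alpha)$-good holds for polynomials of bounded degree by \cite{BG}. We write $3^nB$ for the ball concentric with $B$ and $3^n$ times as large.

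\begin{thm}\label{KM}
Given $n,m,D$, there are $C,\alpha>0$ with the following property. Let $B\subset\R^m$ be a ball, let $h\colon 3^nB\to\GL_n(\R)$ have polynomial entries of degree at most $D$, and let $0<\eta\le\rho\le 1/n$. Suppose that $\sup_{s\in B}|h(s)w|\ge\rho$ for all non-zero $w\in\bigwedge^l\Z^n$, $1\le l\le n$. Then the set of $s\in B$ for which $h(s)\Z^n$ has a non-zero vector of length less than $\eta$ has measure at most $C(\eta/\rho)^\alpha\,\mathrm{vol}(B)$.
\end{thm}

\section{Generic apartments}

An apartment is called \emph{good} if it is contained in $Y$. In this section we show that good apartments exist and branch abundantly.

\begin{defn}[{\bf Families and generic parameters}]
A \emph{family} is an $n\times n$ matrix $g$ over $K[s_1,\dots,s_m]$ with $\det g\in\OO[s_1,\dots,s_m]$. For a possibly empty subset $S$ of an apartment, put
$$
\Omega(g,S)=\{s\in\OO^m\mid \det g(s)\in\OO^\times,\ g(s)S\subset Y\}.
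$$
Finite intersections of such sets are called \emph{basic}. A property holds for \emph{generic} $s\in\OO^m$ if it holds on a non-empty basic set.
\end{defn}

\begin{prop}\label{nondiv}
Let $(g_j,S_j)$ be finitely many pairs as above, all with $m$ variables. Suppose that each $\det g_j$ takes a unit value on $\OO^m$. Suppose also that for every $j$, every $p\in S_j$ and every integral vector $w$, there is $s\in\OO^m$ such that
\begin{equation}\label{N}
\det g_j(s)\in\OO^\times\quad\text{and}\quad\|w\|_{g_j(s)p}\ge1.
\end{equation}
Then $\bigcap_j\Omega(g_j,S_j)\ne\emptyset$.
\end{prop}

\begin{proof}
Represent $g_j$ by real polynomial matrices $g_{j,i}$ of bounded degree. The polynomial $P=\prod_j\det g_j$ has norm $1$, since its factors have non-zero reductions. It is represented by $P_i=\prod_j\det g_{j,i}$. Divide each $P_i$ by its largest coefficient and take the $\omega$-limit. This is a non-zero real polynomial, so it has no zeros on the closure of $3^nB$ for some ball $B\subset\R^m$. Then, $\omega$-almost surely, all $g_{j,i}$ are invertible on $3^nB$. Moreover, any sequence $s_i\in B$ defines a point $s\in\OO^m$ at which $P$, and hence every $\det g_j$, is a unit.

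Fix $j$ and $p=ao\in S_j$, where $a=(a_i)$, $a_i\in\SL_n(\R)$. Put $h_i=a_i^{-1}\mathrm{adj}(g_{j,i})$, and let $h$ be the corresponding polynomial matrix over $K$. Whenever $\det g_j(s)$ is a unit, we have $\|h(s)w\|=\|w\|_{g_j(s)p}$.

Let $\e>0$. We claim that, $\omega$-almost surely, $h_i$ satisfies the hypothesis of Theorem \ref{KM} with $\rho=e^{-\e d_i}$. Otherwise there are $l$ and non-zero $w_i\in\bigwedge^l\Z^n$ with $\sup_B|h_i(s)w_i|<e^{-\e d_i}$ $\omega$-almost surely. Evaluating at the center of $B$, where $h$ is invertible over $K$, we see that $w=(w_i)$ has finite norm. So $w$ is an integral vector. All norms on the space of real polynomials of bounded degree are equivalent. Therefore the polynomial $h(\cdot)w$ has norm at most $e^{-\e}$, which contradicts (\ref{N}).

Let $E_i(j,p,\e)$ be the set of $s\in B$ for which $h_i(s)\Z^n$ has a non-zero vector shorter than $e^{-2\e d_i}$. By Theorem \ref{KM}, its measure has $\omega$-limit $0$. Enumerate the triples $(j,p,\e)$ with $\e$ rational and $p$ in a countable dense subset of $S_j$. Let $N_i\le i$ be maximal such that the first $N_i$ sets $E_i(j,p,\e)$ do not cover $B$, and choose $s_i\in B$ outside them. Then for each triple we have $s_i\notin E_i(j,p,\e)$ $\omega$-almost surely. By Lemma \ref{Y}, the point $s=(s_i)$ satisfies $g_j(s)p\in Y$ for a dense set of $p\in S_j$, and hence for all $p\in S_j$.
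\end{proof}

We write $x[q\leftarrow s]$ for the vector $x$ with its $q$-th coordinate replaced by $s$.

\begin{cor}\label{gen}
\begin{enumerate}
\item[(a)] A finite intersection of non-empty basic subsets of $\OO^m$ is non-empty.
\item[(b)] The preimage of a basic set under a polynomial map with coefficients in $\OO$ is basic. In particular, genericity is preserved by translations and by $\GL_m(\OO)$.
\item[(c)] A polynomial over $\OO$ with non-zero reduction generically takes unit values. In particular, non-empty basic subsets of $\OO$ are infinite.
\item[(d)] If $\Omega$ is basic and $x,z\in\Omega$, then for every $q$ there is $s\in\OO$ such that $x[q\leftarrow s]$ and $z[q\leftarrow s]$ both lie in $\Omega$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{Y}, any element of $\Omega(g_j,S_j)$ satisfies (\ref{N}). This gives (a). Part (b) is clear. For (c), take $g=\mathrm{diag}(P,1,\dots,1)$ and $S=\emptyset$. For (d), each of the two conditions on $s$ defines a non-empty basic set.
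\end{proof}

A conjugate of a family by an element of $\GL_n(K)$ is a family. So we may, and will, use Corollary \ref{gen} in any basis of $K^n$.

\begin{lem}\label{exist}
\begin{enumerate}
\item[(a)] Every point of $Y$ lies in a good apartment.
\item[(b)] Let $A$ be any apartment and let $0<\|t\|<1$. There is a bounded set $E\subset A$ such that $(1+ts)(A\setminus E)\subset Y$ for generic $s\in M_n(\OO)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $p\in X$ as $\kappa ao$, where $\kappa\in\GL_n(\OO)$ and $a$ is diagonal with $\|\det a\|=1$. Put $\mu_l(p)=\|\bigwedge^la^{-1}\|\ge1$. If $\xi_1\ge\dots\ge\xi_n$ have sum $0$ and $l<n$, then $\xi_1+\dots+\xi_l\ge(\xi_1-\xi_n)/n$. So for $l<n$, $\mu_l(p)$ tends to infinity with the distance from $o$ to $p$.

Let $w$ be an integral vector of degree $l$. Some permutation matrix $\pi$ moves the largest coordinate of $\kappa^{-1}w$ to the position of the largest entry of $\bigwedge^la^{-1}$. For $c=\kappa\pi\kappa^{-1}\in\GL_n(\OO)$ we obtain
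\begin{equation}\label{perm}
\|w\|_{c^{-1}p}=\|a^{-1}\kappa^{-1}cw\|=\mu_l(p)\|w\|\ge\mu_l(p).
\end{equation}
Thus Proposition \ref{nondiv} applies to the family $g(s)=s$, $s\in M_n(\OO)$, and to any apartment through $o$. This yields a good apartment through $o$. As $\SL_n(\ZZ)$ is transitive on $Y$, (a) follows.

For (b), the polynomial $Q(s)=a^{-1}\kappa^{-1}(1+s)w$ has degree at most $l$, and $\|Q\|\ge\mu_l(p)$ by (\ref{perm}). So $\|Q(ts)\|\ge\|t\|^l\mu_l(p)$ for some $s\in M_n(\OO)$. In other words, $\|w\|_{gp}\ge\|t\|^l\mu_l(p)$ for $g=(1+ts)^{-1}\in1+tM_n(\OO)$. If $l<n$, the right side is at least $1$ for all $p$ outside a ball that does not depend on $w$. If $l=n$, then $\|w\|_p\ge1$ for every $p$. Now apply Proposition \ref{nondiv} to the family $1+ts$.
\end{proof}

\begin{lem}[{\bf Branching}]\label{branch}
Let $V$ be a sector with tip $y$.
\begin{enumerate}
\item[(a)] If $V\subset Y$, then $V$ lies in a good apartment.
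\item[(b)] If the germ of $V$ at $y$ is contained in $Y$, then it is the intersection of the germs of two flat $r$-balls in $Y$ centered at $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis in which $V$ is the standard sector. Let $U$ be the group of upper unitriangular matrices over $\OO$, parametrized by the entries above the diagonal. Let $S\subset V\cap Y$. We claim that for every permutation matrix $\pi$ there is $u\in U$ with $u\pi S\subset Y$.

This is clear for $\pi=1$. By induction on the number of inversions, it suffices to pass from $\pi$ to $\pi\tau$, where $\tau=(j\ j+1)$ and $\pi(j)<\pi(j+1)$. The condition $u\pi(1+sE_{j+1,j})S\subset Y$ holds for $s=0$, hence for some unit $s$. In rows and columns $j,j+1$ we have
$$
\begin{pmatrix}1&0\\ s&1\end{pmatrix}=
\begin{pmatrix}1&s^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}0&1\\1&0\end{pmatrix}
\begin{pmatrix}s&1\\0&-s^{-1}\end{pmatrix}.
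$$
The last factor fixes $S$ by (B$_1$). Therefore $u(1+s^{-1}E_{\pi(j),\pi(j+1)})\pi\tau S\subset Y$, which proves the claim.

By Corollary \ref{gen}, a generic $u\in U$ maps $\bigcup_\pi\pi S$ into $Y$. Taking $S=V$ gives (a). For (b), let $S$ be the intersection of $V$ with a small closed ball about $y$, so that $D=\bigcup_\pi\pi S$ is a flat ball. Choose $u_1$ with $u_1D\subset Y$. Then choose $u_2$ such that $u_2D\subset Y$ and all entries of $u_1^{-1}u_2$ above the diagonal are units. If the reduction of $u_1^{-1}u_2$ takes a coordinate subspace of $\kk^n$ to a coordinate subspace, then it preserves that subspace, and the subspace belongs to the standard flag. By (B$_3$), the germs of $u_1D$ and $u_2D$ meet exactly in the germ of $V$.
\end{proof}

\section{Germs of sectors}

In this section and the next, $F\colon Y\to Y'$ is a homeomorphism.

\begin{lem}\label{germs}
The map $F$ takes every germ of a sector with tip $y$ that is contained in $Y$ to the germ of a sector with tip $F(y)$.
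\end{lem}

\begin{proof}
Call a germ \emph{thick} if all its representatives contain topological $r$-balls. A finite union of germs of faces is thick if and only if one of the faces is a sector. Consider the thick germs at $y$ of the form $D_1\cap D_2$, where $D_1,D_2\subset Y$ are closed topological $r$-balls with $y\in D_j\setminus\partial D_j$. By Theorem \ref{KL} and (B$_3$), each of them is a finite union of germs of faces, so it contains the germ of a sector. By Lemma \ref{branch}(b), the minimal ones are exactly the germs of sectors contained in $Y$. This description uses only the topology of $Y$.
\end{proof}

Let $\Sigma$ be the simplicial complex of chains of proper non-empty subsets of $\{1,\dots,n\}$. The next lemma is standard.

\begin{lem}\label{cox}
Let $I\mapsto W_I$ be a simplicial embedding of $\Sigma$ into the complex of flags in $\kk^n$. Then there is a basis $v_1,\dots,v_n$ such that either $W_I=\langle v_j\mid j\in I\rangle$ for all $I$, or $W_I=\langle v_j\mid j\notin I\rangle$ for all $I$.
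\end{lem}

\begin{proof}
Comparing adjacent maximal simplices, we see that $\dim W_I=\theta(|I|)$ for a permutation $\theta$ of $\{1,\dots,r\}$. If $|j-l|\ge2$, the link of a chain missing exactly the cardinalities $j,l$ is a $4$-cycle. The incidence graph of a projective plane has no $4$-cycles, so $|\theta(j)-\theta(l)|\ge2$. Hence $\theta$ is the identity or $j\mapsto n-j$. Passing to complements, we may assume that it is the identity. For $|I|\ge2$, the space $W_I$ contains two distinct hyperplanes of the form $W_J$, $J\subset I$. By induction it is the sum of the lines $W_{\{j\}}$, $j\in I$. For the same reason, all $n$ lines together span $\kk^n$.
\end{proof}

\begin{prop}\label{apts}
If $A$ is a good apartment, then so is $F(A)$, and $F$ takes the walls of $A$ to the walls of $F(A)$.
\end{prop}

\begin{proof}
Let $y\in A$. Every face of $A$ with tip $y$ is an intersection of sectors of $A$. By Lemma \ref{germs} and (B$_3$), $F$ takes its germ to the germ of a face, necessarily of the same dimension. This defines a simplicial embedding of $\Sigma$ into the complex of flags in $(\kk')^n$. Lift the basis given by Lemma \ref{cox} to a basis adapted to $F(y)$. We see that near $F(y)$ the set $F(A)$ coincides with an apartment, and that germs of walls at $y$ go to germs of walls.

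The set $F(A)$ is closed in $X'$ and homeomorphic to $\R^r$. With its length metric it is therefore a complete simply connected flat manifold, that is, a Euclidean space. Its segments are local geodesics of $X'$, and hence geodesics, as $X'$ is CAT(0). By Theorem \ref{KL}(a), $F(A)$ is an apartment. The image of a wall is closed, connected, and coincides with a wall near each of its points. So it is a wall.
\end{proof}

The same holds for $F^{-1}$. It follows that $F$ takes the sectors and edges of a good apartment to sectors and edges. If $W$ belongs to a good apartment through $y$, we may thus define a subspace $\phi_y(W)$ by
$$
F\big([y,W)\big)=[F(y),\phi_y(W)).
$$
The map $\phi_y$ is injective. For every good apartment $A\ni y$, it has the following two properties.
\begin{enumerate}
\item[(P$_1$)] On the subspaces belonging to $A$, the map $\phi_y$ either preserves dimensions and inclusions, or takes dimension $j$ to $n-j$ and reverses inclusions. Since $n\ge3$, the image of one line tells which case occurs.
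\item[(P$_2$)] If $y_1\in A$, then $\phi_y$ and $\phi_{y_1}$ agree on the subspaces belonging to $A$.
\end{enumerate}
Indeed, (P$_1$) follows from Lemma \ref{cox}. For (P$_2$), note that two sectors of $A$ are translates of each other if and only if they contain a common sector. So $\phi_y$ and $\phi_{y_1}$ induce the same map on the complete flags belonging to $A$, and hence on subspaces.

\section{Extending homeomorphisms to the building}

Let $\sigma\colon K\to K'$ be a field isomorphism with $\sigma(\OO)=\OO'$. It induces an order isomorphism of the value groups, so $\|\sigma(a)\|=\|a\|^\lambda$ for some $\lambda>0$. A $\sigma$-semilinear bijection $T\colon K^n\to(K')^n$ acts on subspaces and on lattices. The resulting map $X\to X'$ multiplies distances by $\lambda$. The inverse transpose induces an isometry $\delta$ of $X'$ that preserves $Y'$ and acts on subspaces by $W\mapsto W^\perp$. We call the maps $T$ and $\delta T$ \emph{algebraic}.

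\begin{thm}\label{rigid}
Every homeomorphism $F\colon Y\to Y'$ is the restriction of an algebraic map.
\end{thm}

We construct an algebraic map at each point of $Y$, and then show that it does not depend on the point.

\begin{lem}\label{unique}
Let $g\in\GL_n(K)$. Two algebraic maps that agree on the line $Kgx$ for generic $x\in\OO^n$ are equal.
\end{lem}

\begin{proof}
After a change of basis, $g=1$. Either both maps involve $\delta$ or neither does. So they differ by a semilinear bijection $T$ of $K^n$ such that $Tx=c(x)x$ on a non-empty basic set $\Omega$, where $c(x)\in K$. We may assume that the elements of $\Omega$ have unit coordinates. Given $x\in\Omega$, a generic $z$ is independent of $x$ and satisfies $z,x+z\in\Omega$. Additivity of $T$ then gives $c(z)=c(x)$. Using one $z$ for two given vectors $x$, we see that $c$ is constant. Every vector of $\OO^n$ is a difference of two elements of $\Omega$. Hence $T$ is scalar on $\OO^n$, and therefore on $K^n$.
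\end{proof}

The next lemma is a form of the fundamental theorem of projective geometry for generically defined maps.

\begin{lem}\label{local}
Let $A$ be a good apartment defined by a basis $e_1,\dots,e_n$ adapted to $y$. There is an algebraic map $\Phi$ with $\Phi(y)=F(y)$ that agrees with $\phi_y$ on the subspaces belonging to $A$. Moreover, for generic $x\in\bigoplus\OO e_j$, the subspace $\phi_y(Kx)$ is defined and equals $\Phi(Kx)$.
\end{lem}

\begin{proof}
Write $\phi=\phi_y$. Composing $F$ with $\delta$ if necessary, we may assume that $\phi(Ke_j)=K'e_j'$, where $e'_1,\dots,e'_n$ is a basis adapted to $F(y)$. We use coordinates in these two bases.

\smallskip
{\it Step 1. Ratios of coordinates.} For $x\in\OO^n$, let $g_j(x)$ be the identity matrix with its $j$-th column replaced by $x$. Then $\det g_j(x)=x_j$ and $g_j(e_j)=1$. Hence
$$
\Omega=\bigcap_{j=1}^n\Omega(g_j,A)
$$
is a non-empty basic set. It is invariant under multiplication by units, and its elements have unit coordinates.

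Let $x\in\Omega$. The good apartment $g_j(x)A$ passes through $y$ and shares a line with $A$. By (P$_1$), $\phi$ preserves dimensions and inclusions on it. Write $\phi(Kx)=K'x'$ with $\|x'\|=1$. The vectors $x'$ and $e'_l$, $l\ne j$, define an apartment through $F(y)$, so $x'_j$ is a unit. For $l\ne j$, the hyperplane $\langle x,e_q\mid q\ne j,l\rangle$ belongs to $g_j(x)A$ and is determined by $x_j/x_l$. Its image is $\langle x',e'_q\mid q\ne j,l\rangle$. Therefore
$$
x'_j/x'_l=f_{jl}(x_j/x_l)
$$
for a function $f_{jl}$ from $D_{jl}=\{x_j/x_l\mid x\in\Omega\}$ to $(\OO')^\times$.

\smallskip
{\it Step 2. Multiplication.} Fix $j$. For a unit $a$, put $x^a=x[j\leftarrow ax_j]$ and $\Omega_a=\{x\in\Omega\mid x^a\in\Omega\}$. This is a non-empty basic set. In particular, every unit is a quotient of two elements of $D_{jl}$. For $x\in\Omega_a$ let
$$
\rho(x)=f_{jl}(ax_j/x_l)\big/f_{jl}(x_j/x_l).
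$$
This does not depend on $l\ne j$. Indeed, for distinct $j,l,q$ we have $f_{jl}(x_j/x_l)=f_{jq}(x_j/x_q)f_{ql}(x_q/x_l)$, and the last factor is the same for $x$ and $x^a$.

Nor does it depend on $x$. Let $x,z\in\Omega_a$ be scaled so that $x_j=z_j=1$, and let $j,l,q$ be distinct. Choose $s$ with $x[q\leftarrow s],z[q\leftarrow s]\in\Omega_a$. Computing $\rho$ with the indices $l$, $q$, $l$ in turn, we get
$$
\rho(x)=\rho(x[q\leftarrow s])=\rho(z[q\leftarrow s])=\rho(z).
$$
Denote the common value by $\sigma_j(a)$. Choosing $x$ with $x,x^a,x^{ab}\in\Omega$ shows that $\sigma_j\colon\OO^\times\to(\OO')^\times$ is a homomorphism.

Now let $x,z\in\Omega$ be scaled so that $x_l=z_l=1$, and choose $s$ with $x[j\leftarrow s],z[j\leftarrow s]\in\Omega$. Then
$$
\sigma_j(s/x_j)f_{jl}(x_j)=f_{jl}(s)=\sigma_j(s/z_j)f_{jl}(z_j).
$$
Thus $f_{jl}/\sigma_j$ is constant on $D_{jl}$. Since $f_{jl}(s)f_{lj}(1/s)=1$, the homomorphism $\sigma_j/\sigma_l$ is also constant on $D_{jl}$, and hence trivial. So all $\sigma_j$ equal one homomorphism $\sigma$. After multiplying the $e_j'$ by suitable units, we have
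\begin{equation}\label{coord}
\phi(Kx)=K'\big(\sigma(x_1),\dots,\sigma(x_n)\big)\qquad(x\in\Omega).
\end{equation}
As $\phi$ is injective and every $\Omega_a$ is non-empty, $\sigma$ is injective.

\smallskip
{\it Step 3. Addition.} Let $g(t,x)$ be the matrix with columns $e_1+te_2,e_2,\dots,e_{n-1},x$. It is the identity for $(t,x)=(0,e_n)$. So we can fix $(t,x)$ such that $g(t,x)A$ is good, $x\in\Omega$, and both $t$ and $x_2-tx_1$ are units. Put $v=e_1+te_2$. For generic $s\in\OO$, we have $x+sv\in\Omega$ and the apartment $g(t,x+sv)A$ is good, because this holds for $s=0$.

These apartments pass through $y$. The lines $Ke_2$ and $K(x+sv)$ and the plane $\langle x,v\rangle$ belong to them. By (P$_1$) and (\ref{coord}), the vectors
$$
\big(\sigma(x_1+s),\sigma(x_2+st),\sigma(x_3),\dots,\sigma(x_n)\big)
$$
lie in the plane $\phi(\langle x,v\rangle)$. Their last coordinate is a non-zero constant, so they lie on an affine line. Put $b=(x_2-tx_1)/t$ and substitute $x_1+s=bw$, so that $x_2+st=tb(1+w)$. We find that the points $(\sigma(w),\sigma(1+w))$ are collinear for generic $w\in\OO$. Neither coordinate is constant. Hence $\sigma(1+w)=\alpha+\beta\sigma(w)$ for generic $w$, with constants $\alpha,\beta\in K'$, $\beta\ne0$. Consequently, for every unit $u$,
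\begin{equation}\label{add}
\sigma(u+w)=\alpha\sigma(u)+\beta\sigma(w)\quad\text{for generic }w.
\end{equation}
Computing $\sigma(2+w)$ in two ways gives $\alpha\sigma(2)+\beta\sigma(w)=\alpha+\alpha\beta+\beta^2\sigma(w)$. So $\beta=1$, and then $\alpha\ne0$ by injectivity.

For units $u_1,\dots,u_m$ and generic $w$, repeated use of (\ref{add}) gives
$$
\sigma\Big(w+\sum u_j\Big)-\sigma(w)=\alpha\sum\sigma(u_j).
$$
Thus $\sum\sigma(u_j)$ depends only on $\sum u_j$, and $\sigma$ extends to a ring homomorphism $\OO\to\OO'$. If $\sigma(a)=0$, then $a$ is not a unit, so $1+a$ is a unit with image $1$. Hence the extension is injective.

\smallskip
{\it Step 4. Surjectivity.} Define $\Omega'$ and $D'_{12}$ in the same way from $Y'$ and the basis $(e_j')$. Let $x'\in\Omega'$. For each $j$, the map $F^{-1}$ takes $g_j(x')F(A)$ to a good apartment through $y$. Its lines are $Ke_l$, $l\ne j$, and $Kx=\phi^{-1}(K'x')$, where we choose $\|x\|=1$. So $x\in\Omega$, and (\ref{coord}) gives $D'_{12}\subset\sigma(\OO^\times)$. Every unit of $\OO'$ is a quotient of two elements of $D'_{12}$. Therefore $\sigma(\OO)=\OO'$.

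Extend $\sigma$ to an isomorphism $K\to K'$. Applying it to the coordinates gives the required map $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{unique}, the map in Lemma \ref{local} depends only on $y$ and not on $A$. Call it $\Phi_y$. It is defined for every $y\in Y$ by Lemma \ref{exist}(a). It agrees with $\phi_y$ wherever the latter is defined, and $\Phi_y(y)=F(y)$. It remains to prove that $\Phi_{y_1}=\Phi_{y_2}$ for all $y_1,y_2\in Y$.

First suppose that $y_1,y_2$ lie in a good apartment $A$, and use a basis defining $A$. Let $g(x)$ be the identity matrix with first column $(x_1,tx_2,\dots,tx_n)$, where $t\ne0$. If $\|t\|$ is small, then by (\ref{fix}) it fixes $y_1$ and $y_2$ for all $x\in\OO^n$ with $x_1$ a unit. Since $g(e_1)=1$, the apartment $g(x)A$ is good for generic $x$. By (P$_2$), $\Phi_{y_1}$ and $\Phi_{y_2}$ agree on the line spanned by the first column. They are equal by Lemma \ref{unique}. In view of Lemma \ref{branch}(a), $\Phi_y$ is therefore constant on every sector contained in $Y$.

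Next let $A$ be an apartment such that $A\setminus Y$ is bounded. Choose an origin in $A$ and an open ball $E$ about it that contains $A\setminus Y$. Let $C$ be a sector of $A$ with tip at the origin. Any two vectors of $C$ have non-negative inner product. So for $p\in C\setminus E$, the sector $p+C$ avoids $E$ and lies in $Y$. Any two such sectors intersect, and thus $\Phi_y$ is constant on $C\setminus E$. Since $r\ge2$, adjacent sectors $C$ share a ray. Hence $\Phi_y$ is constant on $A\setminus E$.

Finally, let $y_1,y_2\in Y$ be arbitrary. Choose sectors $V_1,V_2\subset Y$ with tips $y_1,y_2$, and an apartment $A$ containing subsectors of both. Choose $t$ with $0<\|t\|<1$ such that $1+tM_n(\OO)$ fixes $y_1$ and $y_2$. By Corollary \ref{gen} and Lemma \ref{exist}(b), a generic $g=1+ts$ maps $V_1$, $V_2$ and the complement of a bounded subset of $A$ into $Y$. The map $\Phi_y$ is constant on $gV_1\ni y_1$, on $gV_2\ni y_2$, and on $gA$ outside a bounded set. The last set meets the first two, so $\Phi_{y_1}=\Phi_{y_2}$.
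\end{proof}

\section{Asymptotic cones of $\SL_n(\Z)$}

We now recover $\QQ$, and then $\ZZ$, from the pair $Y\subset X$. A line in $K^n$ is \emph{rational} if it is spanned by a vector of $\QQ^n$.

\begin{lem}\label{rational}
A line $Kx$ is rational if and only if $\inf_{y\in Y}\|x\|_y>0$.
\end{lem}

\begin{proof}
For a rational line, use Lemma \ref{Y}. Suppose that $Kx$ is not rational. After scaling $x$ and renumbering the coordinates, $x_1=1$ and $x_2=\alpha\notin\QQ$. Represent $\alpha$ by irrational numbers $\alpha_i$. Given $C>0$, take consecutive convergents $p_i/q_i$ and $\tilde p_i/\tilde q_i$ of $\alpha_i$ with $q_i\le e^{Cd_i}<\tilde q_i$. Both $|q_i\alpha_i-p_i|$ and $|\tilde q_i\alpha_i-\tilde p_i|$ are less than $1/\tilde q_i$.

We have $p,q\in\ZZ$, so $q\alpha-p\ne0$ in $K$. This forces $\|\tilde q\|<\infty$, and so $\tilde p,\tilde q\in\ZZ$. Hence a matrix in $\SL_2(\ZZ)$ replaces $x_1,x_2$ by non-zero elements of norm at most $e^{-C}$. Divide the other coordinates with remainder by the new first coordinate; the quotients lie in $\ZZ$. We obtain $\gamma\in\SL_n(\ZZ)$ with $\|x\|_{\gamma^{-1}o}=\|\gamma x\|\le e^{-C}$.
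\end{proof}

For the next step, consider the equation
\begin{equation}\label{rob}
2+abm^2+bz^2=x^2+ay^2
\end{equation}
in rational unknowns $x,y,z$. We need the following facts. The first two are due to J.~Robinson \cite[Section 3]{Rob}, and the third to Masser \cite{Mas}.
\begin{enumerate}
\item[(R$_1$)] Let $a=1$ and let $b\equiv3\pmod4$ be prime. Then (\ref{rob}) is solvable if and only if the denominator of $m\in\Q$ is prime to $2b$.
\item[(R$_2$)] Let $b\equiv1\pmod4$ be prime, and let $a$ be an odd prime that is not a square modulo $b$. Then (\ref{rob}) is solvable if and only if the denominator of $m\in\Q$ is prime to $ab$.
\item[(R$_3$)] If a quadratic equation in three unknowns with integer coefficients of size at most $H$ has a rational solution, then it has one whose numerators and denominators are bounded by a fixed polynomial in $H$.
\end{enumerate}
In (R$_2$) one can always choose $a<b$. Indeed, if $0<c<b$ is a non-residue, then so is $b-c$. One of the two is odd, and it has a prime factor that is a non-residue.

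\begin{lem}\label{integers}
Every field isomorphism $\QQ\to\QQ'$ takes $\ZZ$ onto $\ZZ'$.
\end{lem}

\begin{proof}
We describe $\ZZ$ in terms of the field $\QQ\subset\prod^\omega\Q$. By Lagrange's theorem, the non-negative elements of $\ZZ$, and hence of $\QQ$, are the sums of four squares. For positive $a,b\in\QQ$, let $S_{a,b}$ be the set of $m\in\QQ$ for which (\ref{rob}) is solvable in $\QQ$. By (R$_3$), this is equivalent to solvability in $\prod^\omega\Q$. Call $S_{a,b}$ \emph{inductive} if it contains $0$ and is closed under adding $1$. We claim that $\ZZ$ is the intersection of the inductive sets $S_{a,b}$.

Suppose that an inductive set omits some $m\in\ZZ$. By symmetry we may take $m>0$. By \L o\'s's theorem, there is a least $m_0\in\prod^\omega\N$ for which (\ref{rob}) is not solvable in $\prod^\omega\Q$. Then $0<m_0\le m$, so $m_0\in\ZZ$. Now $m_0-1\in S_{a,b}$ and $m_0\notin S_{a,b}$, a contradiction.

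Conversely, let $m\in\QQ\setminus\ZZ$. Its denominator lies in $\ZZ$ and is divisible by some $p=(p_i)\in\ZZ$ with all $p_i$ prime. Take $(a,b)=(1,3)$ if $p=2$, and $(a,b)=(1,p)$ if $p\equiv3\pmod4$. If $p\equiv1\pmod 4$, take $b=p$ and $a<p$ as in (R$_2$). In each case $a,b\in\ZZ$, and by (R$_1$) or (R$_2$) the set $S_{a,b}$ is inductive and omits $m$.
\end{proof}

Call a positive $N\in\ZZ$ \emph{cofinal} if every element of $\ZZ$ is less than $N^q$ for some $q\in\N$. This is equivalent to $\|N\|>1$. Ring isomorphisms $\ZZ\to\ZZ'$ preserve the order, by Lagrange's theorem, so they preserve cofinal elements.

\begin{proof}[Proof of Theorem \ref{main1}]
Clearly (2) implies (1). Assume (1). By Theorem \ref{rigid}, and since $\delta$ preserves $Y'$, there is a $\sigma$-semilinear algebraic map $T$ with $T(Y)=Y'$. Write $Tx=g\sigma(x)$ with $g\in\GL_n(K')$. Then
$$
\|Tx\|_{Ty}=\|\det g\|^{1/n}\,\|x\|_y^\lambda .
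$$
By Lemma \ref{rational}, $T$ induces a bijection between the rational lines. Applying this to the lines spanned by $e_1,\dots,e_n$ and $e_1+\dots+e_n$, we see that $g$ is a scalar multiple of a matrix over $\QQ'$. Applying it to the lines $K(1,a,0,\dots,0)$, we then get $\sigma(\QQ)=\QQ'$. Lemma \ref{integers} gives (3).

Assume (3), and let $\sigma\colon\ZZ\to\ZZ'$ be an isomorphism. For a cofinal $N$ and a positive $x\in\ZZ$,
$$
\log\|x\|\big/\log\|N\|=\inf\{p/q\mid p,q\in\N,\ q>0,\ x^q\le N^p\}.
$$
Hence $\|\sigma(x)\|=\|x\|^\lambda$ for a constant $\lambda>0$. The distance from $\gamma_1o$ to $\gamma_2o$ is comparable to $\log\|\gamma_1^{-1}\gamma_2\|$. So $\gamma o\mapsto\sigma(\gamma)o'$ is a well-defined bi-Lipschitz bijection $Y\to Y'$.
\end{proof}

\section{The number of cones and the Continuum Hypothesis}

Recall Bennett's theorem that the relation $y=2^x$ is defined in $(\N,+,\cdot,\le)$ by a formula with bounded quantifiers \cite[Chapter V, Section 3]{HP}. The non-negative part of $\ZZ$ is an initial segment of $\prod^\omega\N$ closed under addition and multiplication, so the formula has the same meaning there. Consequently, every ring isomorphism $\ZZ\to\ZZ'$ preserves the relation $y=2^x$.

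\begin{lem}\label{scale}
Let $d_i=2^{k_i^2}$ and $d_i'=2^{l_i^2}$, where $(k_i)$ and $(l_i)$ are increasing sequences of positive integers. If $\ZZ(\omega,d)\cong\ZZ(\omega',d')$, then for every positive integer $m$,
$$
\lio(k_i\bmod m)=\mathrm{lim}^{\omega'}(l_i\bmod m).
$$
\end{lem}

\begin{proof}
For $j\in\prod^\omega\N$ put $N(j)=2^{2^{j^2}}$, and let $k=(k_i)$. Then $\|N(k)\|=2$, while $\|N(j)\|=1$ for $j<k$ and $\|N(j)\|=\infty$ for $j>k$. So $k$ is the only non-negative $j\in\ZZ$ for which $N(j)$ is a cofinal element of $\ZZ$. The same description singles out $l=(l_i)$ in $\ZZ'$. An isomorphism therefore takes $k$ to $l$, and it preserves residues modulo $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The conditions on the limits say that $N=(N_i)$ and $N'=(N_i')$ are cofinal in $\ZZ$ and $\ZZ'$. The two ultraproducts are the intervals $[0,N]$ and $[0,N']$. If $\sigma\colon\ZZ\to\ZZ'$ is an isomorphism, take any cofinal $N$ and put $N'=\sigma(N)$.

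Conversely, suppose that the intervals are elementarily equivalent. They are $\aleph_1$-saturated and have cardinality $2^{\aleph_0}$. Under CH they are saturated, so there is an isomorphism $\iota$ between them \cite{CK}. It preserves the order and takes $M=\lfloor N^{1/3}\rfloor$ to $M'=\lfloor (N')^{1/3}\rfloor$. Since $M$ is cofinal, every non-negative element of $\ZZ$ has a finite expansion in base $M$, and likewise for $\ZZ'$ and $M'$. Applying $\iota$ to the digits gives a bijection between the non-negative parts. Long addition and multiplication of two finite expansions involve only sums, products and divisions with remainder by $M$, all among numbers bounded by a finite multiple of $M^2$. Such numbers are less than $N$, so $\iota$ respects these operations. Hence the bijection extends to a ring isomorphism $\ZZ\to\ZZ'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) For every $2$-adic integer $\theta$, choose an increasing sequence of positive integers with $k_i\equiv\theta\pmod{2^i}$, and put $d_i=2^{k_i^2}$. By Lemma \ref{scale} and Theorem \ref{main1}, distinct $\theta$ give non-homeomorphic cones for any $\omega$. The cone $\Con^\omega(\Gamma,d)$ is isometric to the cone with scaling sequence $(i)$ and with ultrafilter the image of $\omega$ under the injection $i\mapsto d_i$. This gives the second form of the statement.

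(2) If CH holds, then by Theorem \ref{main3} the theory of $[0,N]$, for any cofinal $N$, determines the cone up to homeomorphism. There are at most $2^{\aleph_0}$ such theories, and (1) gives equality.

Suppose that CH fails. The spaces $X$ are bi-Lipschitz equivalent to the cones of a uniform lattice in $\SL_n(\R)$, so they have $2^{2^{\aleph_0}}$ homeomorphism types \cite[Theorem 1.1]{KSTT}. By Theorem \ref{rigid}, if $Y$ and $Y'$ are homeomorphic, then so are $X$ and $X'$. Thus $\Gamma$ has at least $2^{2^{\aleph_0}}$ cones. This is also the number of pairs $(\omega,d)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{relhyp}]
The cone $\Con^\omega(G,d)$ is tree-graded with pieces bi-Lipschitz equivalent to $Y$. The space $Y$ has no cut points \cite{DMS}. So the pieces are the maximal path-connected subsets with more than one point and without cut points \cite[Section 2]{DS}. A homeomorphism between cones of $G$ thus gives a homeomorphism $Y\to Y'$. Conversely, if $Y$ and $Y'$ are bi-Lipschitz equivalent, then so are the corresponding cones of $G$ by \cite[Theorem 1.3 and Lemma 6.4]{OS}. Now apply Theorems \ref{main1} and \ref{main2}.
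\end{proof}

\end{document}
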